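\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Qcat}{Qcat}
\def\co{\colon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The category of connected sum can drop]{The Lusternik-Schnirelmann category of connected sum can drop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the formula $\cat(M\sharp N)=\max\{\cat M,\cat N\}$ fails for a pair of sphere bundles over spheres. This also disproves Rudyak's conjecture on maps of degree one. We prove the formula for all closed manifolds with $\cat$ replaced by its stabilization $\Qcat$, and for $\cat$ itself in a metastable range, which for simply connected manifolds is sharp up to an additive constant.
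\end{abstract}

\section{Introduction}

The \emph{Lusternik-Schnirelmann category} $\cat X$ of a space $X$ is one less than the smallest number of open sets that cover $X$ and have null-homotopic inclusions in $X$. A smooth function on a closed manifold $M$ has at least $\cat M+1$ critical points. We refer to \cite{CLOT} for this and other applications. All manifolds below are smooth and connected.

Iwase \cite{Iw1,Iw2} showed that the category of a product need not be what one expects: Ganea's formula $\cat(X\times S^q)=\cat X+1$ can fail, even for manifolds. For connected sums the expected formula is
\begin{equation}\label{formula}
\cat(M\sharp N)=\max\{\cat M,\cat N\}.
\end{equation}
The inequality $\le$ is due to Newton \cite{Ne} for categories greater than two, and to Dranishnikov \cite{Dr1} in general. Dranishnikov and Sadykov asserted the equality for orientable manifolds in \cite{DS1}, and for all closed manifolds in \cite{DS2}.

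The inequality $\ge$ is a special case of Rudyak's conjecture \cite{Ru}, which says that $\cat X\ge\cat M$ whenever there is a map $X\to M$ of degree one between closed oriented manifolds. The conjecture has been proved for certain normal maps \cite{DSc} and in some low-dimensional cases \cite{DK}. Dranishnikov \cite{Dr2} proposed a possible counterexample based on products of Iwase's manifolds.

It turns out that (\ref{formula}) is false, so the main theorem of \cite{DS2} has to be corrected before it can be extended.

\begin{theorem}\label{counter}
There are an $S^3$-bundle $M$ over $S^{22}$ and an $S^{21}$-bundle $N$ over $S^4$ such that
$$\cat M=3,\qquad \cat N=2,\qquad \cat(M\sharp N)=2.$$
\end{theorem}

These manifolds are simply connected, so they contradict \cite[Theorem 1]{DS1} as well. Remark~\ref{gap} identifies the step of \cite{DS2} that fails. The collapsing map $M\sharp N\to M$ has degree one, and we obtain the following.

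\begin{corollary}
Rudyak's conjecture is false.
\end{corollary}

The next theorem replaces (\ref{formula}). It involves the fiberwise stabilization $\Qcat\le\cat$ of Scheerer, Stanley and Tanr\'e \cite{SST}, recalled in Section~\ref{stable}.

\begin{theorem}\label{main}
Let $M$ and $N$ be closed $n$-manifolds, orientable or not, with $n\ge3$ and $\cat M\ge\cat N$.

(1) $\Qcat(M\sharp N)=\max\{\Qcat M,\Qcat N\}$.

(2) $\cat M-1\le\cat(M\sharp N)\le\cat M$.

(3) If $\Qcat M=\cat M$, then $\cat(M\sharp N)=\cat M$. This is the case if $M$ is $(c-1)$-connected, $c\ge1$, and $n\le 2c\cat M-3$.
\end{theorem}

Part (2) is what the valid arguments of \cite{DS2} give. The range in (3) is the one that appears in \cite{DSc}, but the collapsing map need not be normal, and we impose no further condition on $N$. For simply connected $M$ the range is $n\le4\cat M-3$, and it is nearly optimal.

\begin{theorem}\label{sharp}
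For every $r\ge11$ with $r\equiv3\pmod 8$ there are closed simply connected manifolds $M$ and $N$ of dimension $4r+7$ such that
$$\cat M=r,\qquad \cat N=2,\qquad \cat(M\sharp N)=r-1.$$
\end{theorem}

As in \cite{DS2}, our tool is the Berstein-Hilton invariant. We show that a twisted sphere bundle $N$ can cancel an unstable invariant of $M$. Theorem~\ref{counter} then follows from computations of Iwase and Toda. Theorem~\ref{sharp} does not use those computations, and rests on a theorem of Mahowald.

\section{The Berstein-Hilton invariant}

\subsection{Ganea fibrations}
Base spaces are connected and have the homotopy type of pointed CW-complexes. Sections are pointed. The Ganea fibration $p_k\co G_kX\to X$ is the fiberwise join of $k+1$ copies of the path fibration $PX\to X$. Its fiber is $F_kX=*^{k+1}\Omega X$. We use the following facts \cite{CLOT}. The fibration $p_k$ has a section if and only if $\cat X\le k$. The inclusion $F_kX\to F_{k+1}X$ is null-homotopic. There are equivalences $G_1X\simeq\Sigma\Omega X$ and $G_{k+1}X\simeq G_kX\cup CF_kX$ over $X$, where the cone maps to the base point.

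A \emph{$d$-equivalence} is a map that is bijective on $\pi_i$ for $i<d$ and surjective on $\pi_d$. If $X$ is $(c-1)$-connected, then $F_kX$ is $((k+1)c-2)$-connected. If $f\co X\to Y$ is a $d$-equivalence of $(c-1)$-connected spaces, $d\ge2$, then
\begin{equation}\label{conn}
F_kX\to F_kY\ \text{ is a $(kc+d-1)$-equivalence;}
\end{equation}
see \cite[Proposition 5.7]{DKR}. Thus a section of $f^*p_k^Y$ lifts to $G_kX$ when $\dim X\le kc+d-1$, which proves the next lemma.

\begin{lemma}\label{pull}
If $f$ is as above, $\cat Y\le k$ and $\dim X\le kc+d-1$, then $\cat X\le k$.
\end{lemma}

\subsection{Definition of the invariant}
Let $i\ge2$ and $k\ge1$. For $\alpha\in\pi_i(X)$, let $s(\alpha)\in\pi_i(\Sigma\Omega X)$ be the suspension of the adjoint of $\alpha$. We use the same symbol for its image in $\pi_i(G_kX)$. Then $s$ is a natural homomorphism that splits $(p_k)_*$. Hence $\pi_i(F_kX)$ is a subgroup of $\pi_i(G_kX)$, with the natural retraction
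$$\rho(u)=u-s((p_k)_*u).$$
It has two properties.

\smallskip
(P1) If $k\ge2$ and $u$ comes from $G_{k-1}X$, then $\rho(u)=0$. Indeed, $\rho(u)$ then comes from $F_{k-1}X$.

(P2) If $h$ is a suspension, then $s(\alpha\circ h)=s(\alpha)\circ h$, and therefore $\rho(u\circ h)=\rho(u)\circ h$.
\smallskip

The \emph{Berstein-Hilton invariant} \cite{BH} of $\alpha$ with respect to a section $\lambda$ of $p_k$ is
$$H_\lambda(\alpha)=\rho(\lambda_*\alpha)\in\pi_i(F_kX).$$
It is additive in $\alpha$. A map $\lambda$ with $p_k\lambda$ homotopic to the identity can be deformed to a section, and we treat it as one.

\subsection{Attaching a cell}
The two lemmas below are known; compare \cite[Theorems 5 and 19]{DS2}. We include their short proofs.

\begin{lemma}\label{cell}
Let $X=A\cup_\psi e^n$, $n\ge3$. If $H_\lambda(\psi)=0$ for a section $\lambda$ of $p_k^A$, then $\cat X\le k$.
\end{lemma}
\begin{proof}
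The class $\lambda_*\psi=s(\psi)$ vanishes in $G_kX$, so $\lambda$ extends to a map $X\to G_kX$. Its projection to $X$ differs from the identity by some $z\in\pi_n(X)$ on the cell. Correct the extension by $s(z)$.
\end{proof}

For a closed $n$-manifold $M$, let $M^\bullet$ be the complement of an open disc, and let $\partial_M\in\pi_{n-1}(M^\bullet)$ be the class of the boundary sphere.

\begin{lemma}\label{punct}
Let $n\ge3$ and $k\ge2$. Then $\cat M\le k$ if and only if $p_k^{M^\bullet}$ has a section $\lambda$ with $H_\lambda(\partial_M)=0$.
\end{lemma}
\begin{proof}
One direction is Lemma~\ref{cell}. Conversely, let $\mu$ be a section over $M$. By (\ref{conn}), $F_kM^\bullet\to F_kM$ is an $n$-equivalence. So $\mu|M^\bullet$ lifts up to homotopy to a section $\lambda$ of $p_k^{M^\bullet}$. The image of $H_\lambda(\partial_M)$ under the isomorphism $\pi_{n-1}(F_kM^\bullet)\to\pi_{n-1}(F_kM)$ is $H_\mu(0)=0$.
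\end{proof}

We have $(M\sharp N)^\bullet\simeq M^\bullet\vee N^\bullet$. With suitable orientations of the boundary spheres, $\partial_{M\sharp N}=\partial_M+\partial_N$.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
A closed manifold has category one exactly when it is a homotopy sphere, and $M\sharp N$ is a homotopy sphere exactly when both summands are. So we may assume that $\cat M\ge2$ and $\cat(M\sharp N)\ge2$.

For $k=\cat M$, Lemma~\ref{punct} gives sections over $M^\bullet$ and $N^\bullet$. The invariant of $\partial_M+\partial_N$ for their union is zero, so $\cat(M\sharp N)\le k$. The same lemma shows that $\cat(M\sharp N)^\bullet\le\cat(M\sharp N)$. Since $M^\bullet$ is a retract of $(M\sharp N)^\bullet$, we get $\cat M\le\cat M^\bullet+1\le\cat(M\sharp N)+1$.
\end{proof}

\section{Cancellation of the Berstein-Hilton invariant}

\subsection{Twisted sphere bundles}
Let $a\in\{4,8\}$, $b>a+1$, $n=a+b$, and $\theta\in\pi_{n-1}(S^b)$. This group is stable, so $\theta$ is a suspension. The homomorphism $J\co\pi_{a-1}(SO(b))\to\pi_{n-1}(S^b)$ is onto. By James and Whitehead \cite{JW}, there is therefore a linear $S^b$-bundle $N_\theta$ over $S^a$, with a section, such that
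$$N_\theta=(S^a\vee S^b)\cup_\beta e^n,\qquad \beta=\pm[\iota_a,\iota_b]+\iota_b\circ\theta.$$
Here $\iota_a,\iota_b$ are the inclusions. The cell structure and the cup product show that $\cat N_\theta=2$. We orient $N_\theta$ so that $\partial_{N_\theta}=\beta$.

\subsection{Wedge sum with $S^a\vee S^b$}

\begin{prop}\label{cancel}
Let $k\ge2$, let $\lambda$ be a section of $p_k^A$, and let $\psi\in\pi_{n-1}(A)$. Suppose that
$$H_\lambda(\psi)=j\circ\gamma\circ\theta,$$
where $j\in\pi_l(F_kA)$, $l\ge2$, and $\gamma\in\pi_b(S^l)$ is a suspension with $\Sigma^{a-1}\gamma=0$. Then
$$\cat\big((A\vee S^a\vee S^b)\cup_{\psi+\beta}e^n\big)\le k.$$
\end{prop}
\begin{proof}
Let $W=A\vee S^a\vee S^b$. In the homotopy groups of $G_kW$ put $x=s(\iota_a)$, $y=s(\iota_b)$ and $\phi=j\circ\gamma$. Define $\mu\co W\to G_kW$ to be $\lambda$ on $A$, $x$ on $S^a$, and $y-\phi$ on $S^b$. Since $\phi$ lies in the fiber, $\mu$ is a section. Since $\theta$ is a suspension,
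$$\mu_*\beta=\big(\pm[x,y]+y\circ\theta\big)\mp[x,\phi]-\phi\circ\theta.$$
The term in parentheses comes from $G_1W$, so $\rho$ annihilates it by (P1). Since $\gamma$ is a suspension,
$$[x,\phi]=\pm[x,j]\circ\Sigma^{a-1}\gamma=0.$$
Hence $H_\mu(\beta)=-j\circ\gamma\circ\theta=-H_\mu(\psi)$. Apply Lemma~\ref{cell}.
\end{proof}

\begin{remark}\label{gap}
Let $R\co G_k(A\vee B)\to G_kA$ be induced by the retraction $q\co A\vee B\to A$, and let $\mu$ be a section over $A\vee B$. The proof of \cite[Proposition 7]{DS2} uses the equality $R_*\mu_*=(R\mu|A)_*q_*$ on homotopy groups. However, $R\mu|B$ is a map $B\to F_kA$ that can be nontrivial on homotopy groups. For the section above it equals $-j\circ\gamma$ on $S^b$. That proposition is used for Lemma 9 and for the ``only if'' part of Theorem 14 in \cite{DS2}. The classes $\psi$ and $\beta$ of the next section are a counterexample to the latter.
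\end{remark}

\section{Sphere bundles over spheres}

An $S^d$-bundle over $S^{t+1}$ has a cell structure
$$E=Q\cup_\psi e^{d+t+1},\qquad Q=S^d\cup_\alpha e^{t+1}.$$
Let $H_1(\alpha)\in\pi_t(F_1S^d)$ be the invariant of $\alpha$ for the homotopically unique section of $p_1^{S^d}$. The inclusions $S^{d-1}\subset\Omega S^d\subset\Omega Q$ induce a map
$$I\co\Sigma^dF_1S^d\simeq S^{d-1}*F_1S^d\to F_2Q.$$

\begin{theorem}[{Iwase \cite[\S2]{Iw2}}]\label{iwase}
Let $t>d>1$ and $\Sigma^dH_1(\alpha)\ne0$. Then $\cat E=3$, and $p_2^Q$ has a section $\lambda$ with $H_\lambda(\psi)=\pm I\circ\Sigma^dH_1(\alpha)$.
\end{theorem}

We use Toda's notation \cite{To}. Thus $\eta_i,\nu_i,\sigma_i$ are the $2$-primary Hopf classes on $S^i$, $\nu'\in\pi_6(S^3)$, and $\bar\varepsilon_i=\Sigma^{i-3}\bar\varepsilon_3\in\pi_{i+15}(S^i)$. We need four of his results.

\smallskip
(T1) The Hopf invariant of $\nu'$ is $\eta_5$ \cite[(5.3)]{To}.

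(T2) $\eta_8\bar\varepsilon_9\ne0$ in $\pi_{24}(S^8)$ \cite[Theorem 12.6]{To}.

(T3) $\eta_5\bar\varepsilon_6=\nu_5\sigma_8\nu_{15}\nu_{18}$ \cite[Lemma 12.10]{To}.

(T4) $\sigma_{12}\nu_{19}=0$ \cite[(7.20)]{To}.

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $M$ be the principal $S^3$-bundle over $S^{22}$ with clutching class $\alpha=\nu'\circ\bar\varepsilon_6\in\pi_{21}(S^3)$. Then
$$M=Q\cup_\psi e^{25},\qquad Q=S^3\cup_\alpha e^{22}\simeq M^\bullet.$$
The space $F_1S^3$ is homotopy equivalent to a wedge of $S^5$ and spheres of dimension at least $7$. By (T1) and (P2), $H_1(\alpha)$ is the class $\eta_5\bar\varepsilon_6$ on the summand $S^5$. So $\Sigma^3H_1(\alpha)$ is the class $\eta_8\bar\varepsilon_9$ on the summand $S^8$, and it is nonzero by (T2). By Theorem~\ref{iwase}, $\cat M=3$, and there is a section $\lambda$ of $p_2^Q$ with
$$H_\lambda(\psi)=j\circ\eta_8\bar\varepsilon_9\qquad\text{for some }j\in\pi_8(F_2Q).$$

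Put $\gamma=\nu_8\sigma_{11}\nu_{18}\in\pi_{21}(S^8)$ and $\theta=\nu_{21}$. By (T3), $\eta_8\bar\varepsilon_9=\gamma\circ\theta$. The class $\gamma$ is the suspension of $\nu_7\sigma_{10}\nu_{17}$, and by (T4),
$$\Sigma^3\gamma=\nu_{11}\circ(\sigma_{14}\nu_{21})=0.$$
Take $N=N_\theta$ with $a=4$ and $b=21$. Then
$$M\sharp N\simeq(Q\vee S^4\vee S^{21})\cup_{\psi+\beta}e^{25},$$
and Proposition~\ref{cancel} gives $\cat(M\sharp N)\le2$. Equality holds because $M\sharp N$ is not a homotopy sphere.
\end{proof}

\section{The stable category}\label{stable}

\subsection{The Euler class}
Let $p\co E\to X$ be a fibration with fiber $F$. The sequences $F_+\to S^0\to SF$, where $SF$ is the unreduced suspension, form a cofibration sequence of spectra parametrized by $X$. The \emph{stable cohomotopy Euler class} $e(p)$ is the image of the unit section of the middle term. It vanishes if $p$ has a section. The converse holds if $F$ is $q$-connected and $\dim X\le2q+1$ \cite[\S3]{KW}.

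\begin{definition}
For a finite complex $X$, $\Qcat X$ is the least $k$ with $e(p_k^X)=0$.
\end{definition}

This is the form of the invariant of \cite{SST} that we use. The inclusions $G_kX\subset G_{k+1}X$ show that $e(p_k^X)=0$ for all $k\ge\Qcat X$. Clearly $\Qcat X\le\cat X$.

Let $X$ be a closed $n$-manifold with stable normal bundle $\nu$, taken of virtual rank zero. We write $Z^\nu$ for the Thom spectrum of the pullback of $\nu$ to a space $Z$ over $X$, and $[X]\in\pi_n(X^\nu)$ for the Pontryagin-Thom class. Poincar\'e duality for parametrized spectra \cite[\S4]{KW} is natural in the coefficients. It takes the unit to $[X]$, and hence $e(p)$ to the image of $[X]$ in the cofiber of $E^\nu\to X^\nu$. Thus
\begin{equation}\label{dual}
e(p)=0\quad\Longleftrightarrow\quad [X]\text{ lifts to }\pi_n(E^\nu).
\end{equation}

\subsection{Ganea fibrations of a wedge}
The retraction in Remark~\ref{gap} loses track of what happens over $B$. The next lemma retains that information.

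\begin{lemma}\label{wedge}
Let $W=A\vee B$. Then $p_k^W$ factors up to homotopy through $p_k^A\vee1\co G_kA\vee B\to W$.
\end{lemma}
\begin{proof}
Let $\Phi_k$ be the homotopy fiber of $p_k^A\vee1$. We claim that the natural map $\Phi_k\to\Phi_{k+1}$ is null-homotopic.

Let $P_A$ and $P_B$ be the restrictions of the path fibration $PW\to W$ to $A$ and $B$, and put $E_k=G_kA\times_AP_A$. Pulling back $PW$ exhibits $\Phi_k$ as the homotopy pushout of
$$E_k\leftarrow\Omega W\to P_B.$$
The retraction $q\co W\to A$ takes a path $\omega\in P_A$ to a path $q\omega\in PA$ with the same endpoint. Let $Z$ be the mapping cylinder of $E_k\to P_A$. Since $G_{k+1}A=G_kA*_APA$, the formula
$$(g,\omega,t)\mapsto\big((1-t)g+t\,q\omega,\ \omega\big)$$
extends the inclusion $E_k\to E_{k+1}$ over $Z$. Hence $\Phi_k\to\Phi_{k+1}$ factors through the homotopy pushout of $Z\leftarrow\Omega W\to P_B$. The equivalence $Z\to P_A$ identifies this pushout with that of $P_A\leftarrow\Omega W\to P_B$, which is the contractible space $PW$. This proves the claim.

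Now turn the maps $p_k^A\vee1$ into fibrations and argue by induction. The contractible space $G_0W$ lifts. A lift of $G_kW$ restricts to a map $F_kW\to\Phi_k$, which is null-homotopic in $\Phi_{k+1}$. The null-homotopy extends the lift to $G_kW\cup CF_kW\simeq G_{k+1}W$.
\end{proof}

\subsection{Connected sums}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $X=M\sharp N$, and let $V$ be the cobordism from $M\sqcup N$ to $X$ obtained by attaching a $1$-handle. Then $V\simeq M\vee N$ and $V\simeq X\cup e^n$. The stable normal bundle $\nu$ of $V$ restricts to those of $M$, $N$ and $X$, and
$$[X]=[M]+[N]\quad\text{in }\pi_n(V^\nu).$$

Suppose that $\Qcat X\le k$. By (\ref{dual}) and naturality, $[M]+[N]$ lifts to $(G_kV)^\nu$. By Lemma~\ref{wedge} it lifts to $(G_kM\vee N)^\nu$. The class $[N]$ obviously lifts there as well. So $[M]$ vanishes in the cofiber of
$$(G_kM\vee N)^\nu\to(M\vee N)^\nu.$$
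By excision, this cofiber is equivalent to that of $(G_kM)^\nu\to M^\nu$. Hence $\Qcat M\le k$ by (\ref{dual}). Similarly, $\Qcat N\le k$.

Conversely, let $k=\max\{\Qcat M,\Qcat N\}$, and suppose first that $k\ge2$. Let $C_X$ be the cofiber of $(G_kX)^\nu\to X^\nu$, and define $C_V$ likewise. The class $[X]=[M]+[N]$ vanishes in $C_V$, so it suffices to show that $\pi_n(C_X)\to\pi_n(C_V)$ is injective.

The spectrum $C_X$ is the homology of $X$ with coefficients in the parametrized spectrum with fiber $SF_kX\wedge S^\nu$. By (\ref{conn}), replacing $F_kX$ by $F_kV$ is an $(n+k-1)$-equivalence. Replacing the base $X$ by $V\simeq X\cup e^n$ then gives a map with $(n+k)$-connected cofiber, since $SF_kV$ is $k$-connected. Both maps are injective on $\pi_n$.

If $k\le1$, then by (\ref{dual}) the twisted fundamental homology class of $M$ lifts to $G_1M$. So $p_1^*$ is injective on cohomology with any local coefficients. Since $G_1M$ is a suspension, all products of classes of positive degree in $M$ vanish. By Poincar\'e duality, $H^i(M;L)=0$ for $0<i<n$ and every local system $L$. Thus $M$ is a homotopy sphere. The same holds for $N$, and hence for $X$, so all three have $\Qcat=1$.
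\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Parts (1) and (2) give
$$\Qcat M\le\Qcat(M\sharp N)\le\cat(M\sharp N)\le\cat M,$$
which proves the first assertion. Let $M$ be $(c-1)$-connected and $r=\cat M$. The fibration $p_{r-1}^M$ has no section, and its fiber is $(rc-2)$-connected. If $n\le2(rc-2)+1$, then $e(p_{r-1}^M)\ne0$. Hence $\Qcat M=r$.
\end{proof}

\section{Manifolds of large category}

Fix $r$ as in Theorem~\ref{sharp}, and put
$$k=r-1,\qquad m=2r+1,\qquad n=4r+7,\qquad b=n-8.$$

\subsection{An unstable class}
Since $m\equiv7\pmod{16}$, the sphere $S^m$ has seven independent vector fields. The Whitehead square $[\iota_m,\iota_m]$ is, up to sign, the image under $J$ of the clutching class of $TS^m$. It is therefore a sevenfold suspension. Write $[\iota_m,\iota_m]=\Sigma^5\delta$ with $\delta\in\pi_{2m-6}(S^{m-5})$.

Mahowald's theorem, proved in \cite[\S5]{GM}, states that $[\iota_m,\sigma_m]\ne0$ for $m\equiv7\pmod{16}$, $m\ge23$. This class equals $[\iota_m,\iota_m]\circ\sigma_{2m-1}$. Put
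$$h=\Sigma(\delta\circ\sigma_{2m-6})\in\pi_{n-3}(S^{2r-3}),\qquad\gamma=\Sigma^3\delta\in\pi_b(S^{2r-1}).$$
Since $\Sigma[\iota_m,\iota_m]=0$, we have
\begin{equation}\label{h}
\Sigma^3h\ne0,\qquad\Sigma^2h=\gamma\circ\sigma_b,\qquad\Sigma^3\gamma=0.
\end{equation}

\subsection{A twisted product of spheres}
We use relative Whitehead products \cite{BM}. For a pair $(X,Y)$ of simply connected spaces, $x\in\pi_2(Y)$ and $\chi\in\pi_{2r-2}(X,Y)$, the product $[x,\chi]\in\pi_{2r-1}(X,Y)$ is natural and bilinear. We write $Ch$ for the cone on $h$. As $h$ is a suspension,
$$\partial[x,\chi]=\pm[x,\partial\chi],\qquad[x,\chi\circ Ch]=\pm[x,\chi]\circ C(\Sigma h).$$
The signs depend only on the dimensions.

Give $T=(S^2)^r$ the product cell structure, with skeleta $K=T^{(2r-4)}$ and $T'=T^{(2r-2)}$. Let $x_i\in\pi_2(K)$ be the $i$-th factor. Let $\chi_i\in\pi_{2r-2}(T',K)$ be the cell that omits this factor, and let $w_i=\partial\chi_i$. Let $w\in\pi_{2r-1}(T')$ attach the top cell.

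For suitable orientations, the image of $w$ in $\pi_{2r-1}(T',K)$ is $\sum_i[x_i,\chi_i]$; see \cite{NT}. (The group is generated by the classes $[x_j,\chi_i]$ and $\chi_i\circ C\eta$, and the coefficients of $w$ are given by the cup products and by $Sq^2=0$ in $T$.) In particular,
\begin{equation}\label{jacobi}
\sum_i[x_i,w_i]=0\quad\text{in }\pi_{2r-2}(K).
\end{equation}

Form $A$ by attaching $(n-2)$-cells $\chi_i'$ to $K$ along the maps $w_i\circ h$. The identity of $K$ extends to $g\co A\to T'$ with $g_*\chi_i'=\chi_i\circ Ch$. By (\ref{jacobi}), the class
$$z=\sum_i[x_i,\chi_i']\in\pi_{n-1}(A,K)$$
has boundary $\pm(\sum_i[x_i,w_i])\circ\Sigma h=0$. Moreover, $g_*z$ is the image of $\pm w\circ\Sigma^2h$. We may therefore lift $\pm z$ to a class $\psi\in\pi_{n-1}(A)$, and adjust it by an element of $\pi_{n-1}(K)$, so that
$$g_*\psi=w\circ\Sigma^2h.$$
Put $D=A\cup_\psi e^n$. Then $g$ extends to a map $D\to T$, and the induced map $S^n=D/A\to T/T'=S^{2r}$ is $\pm\Sigma^3h$.

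\begin{lemma}\label{invariant}
There is a section $\lambda$ of $p_k^A$ with $H_\lambda(\psi)=j\circ\Sigma^2h$ for some $j\in\pi_{2r-1}(F_kA)$.
\end{lemma}
\begin{proof}
Let $G=G_kA$ and $G'=G_{k-1}A$. The cells of $K$ of positive dimension lie in $r-2$ different dimensions, so $\cat K\le k-1$. Hence the inclusion $K\to A$ has a lift $\lambda_0\co K\to G'$. Write
$$(\lambda_0)_*w_i=s(w_i)+v_i,\qquad v_i\in\pi_{2r-3}(F_{k-1}A).$$
Since $F_{k-1}A\to F_kA$ is null-homotopic, $v_i=\partial u_i$ for some $u_i\in\pi_{2r-2}(G,G')$. Since $w_i\circ h=0$ in $A$, (P2) gives $(\lambda_0)_*(w_i\circ h)=v_i\circ h$ in $G'$. So $\lambda_0$ extends to a map
$$\lambda\co(A,K)\to(G,G')\quad\text{with}\quad\lambda_*\chi_i'=u_i\circ Ch.$$
As in Lemma~\ref{cell}, we make $\lambda$ a section by correcting it on the cells $\chi_i'$ by classes in the image of $s$. These come from $G'$, so they do not change the relative classes $\lambda_*\chi_i'$.

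Since $F_{k-1}A$ is $2$-connected, $(\lambda_0)_*x_i=s(x_i)$. Thus the image of $\lambda_*\psi$ in $\pi_{n-1}(G,G')$ is $\pm u\circ C(\Sigma h)$, where
$$u=\sum_i[s(x_i),u_i]\in\pi_{2r-1}(G,G').$$
Applying $(\lambda_0)_*$ to (\ref{jacobi}), we get
$$\pm\partial u=\sum_i[s(x_i),v_i]=-\sum_i[s(x_i),s(w_i)].$$
The last sum comes from $G_1A$ and projects to zero in $A$. As $k-1\ge2$, it vanishes in $G'$ by (P1). Hence $u$ lifts to a class $\tilde u\in\pi_{2r-1}(G)$, and $\lambda_*\psi$ differs from $\pm\tilde u\circ\Sigma^2h$ by a class from $G'$. By (P1) and (P2), $H_\lambda(\psi)=\pm\rho(\tilde u)\circ\Sigma^2h$.
\end{proof}

\subsection{Surgery}
Put $d=n-2r+4$. Note that $H_i(D)=0$ for $2r-4<i<n-2$, and that $d<n-2$.

\begin{lemma}\label{surgery}
There are a closed, simply connected, stably parallelizable $n$-manifold $M$ and a $d$-equivalence $f\co M\to D$ that is an isomorphism on $H_n$.
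\end{lemma}
\begin{proof}
The complex $T$ splits stably as the wedge of its cells, so it retracts stably onto $K$. Composing with $g$, we obtain a stable equivalence $A\to K\vee A/K$. The class $\psi$ vanishes in $T$ because $w$ does. It vanishes in $A/K$ because the $x_i$ do. So $\psi$ is stably trivial, and there is a stable map $S^n\to D$ of degree one.

The Pontryagin-Thom construction gives a framed manifold $M_0$ and a map $M_0\to D$ of degree one. Write $n=2q+1$, so that $q=2r+3$. By surgery below the middle dimension \cite[Theorem 1.2]{Wa}, we may assume that this map is a $q$-equivalence. Then $H_{q-1}(M_0)=0$, and $H_{q+1}(M_0)$ is free by duality.

The homotopy fiber $\Phi$ of $M_0\to D$ is $(q-1)$-connected. By the Serre exact sequence, $H_i(\Phi)\to H_i(M_0)$ is bijective for $i=q$ and surjective for $i=q+1$. The Hurewicz map of $\Phi$ is onto in degree $q+1$. So there is a map $L\to\Phi$, where $L$ is the wedge of a Moore space of type $(H_q(M_0),q)$ and some $(q+1)$-spheres, such that $L\to M_0$ is an isomorphism on $H_q$ and $H_{q+1}$.

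The map $M_0\to D$ extends over $P=M_0\cup CL$. The homology of $P$ is that of $M_0$ with the degrees $q$ and $q+1$ removed. Thus $P$ is a simply connected Poincar\'e complex, and $M_0\to P$ is a normal map of degree one for the trivial bundle. Since $n$ is odd, it is normally cobordant to a homotopy equivalence $M\to P$ \cite[Chapter II]{Br}.

The composite $f\co M\to D$ has degree one and is an isomorphism on $H_i$ for $i\le q+1$. By duality, $H_i(M)=0$ for $2r-4<i<d$. So $f$ is bijective on $H_i$ for $i<d$. It is surjective on $H_d$ because $H_d(D)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $M$ be as in Lemma~\ref{surgery}, and let $N=N_\theta$ with $a=8$ and $\theta=\sigma_b$.

We first show that $\cat M\ge r$. The composite
$$\phi\co M\to D\to T\to S^2\wedge\dots\wedge S^2=S^{2r}$$
factors through the $r$-fold reduced diagonal of $M$. If $\cat M<r$, it is therefore null-homotopic. On the other hand, $\phi=\pm\Sigma^3h\circ\kappa$, where $\kappa\co M\to D/A=S^n$ has degree $\pm1$.

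The homology of $M$ is free and vanishes for $2r-4<i<d$. So $M$ has a CW model with no cells in these dimensions. Let $K_M$ be its $(2r-4)$-skeleton. The map $\kappa$ factors through a map $\bar\kappa\co M/K_M\to S^n$. Since $[\Sigma K_M,S^{2r}]=0$, a null-homotopy of $\phi$ implies that $\Sigma^3h\circ\bar\kappa$ is null-homotopic.

The space $M/K_M$ is $(d-1)$-connected and $n\le2d-2$, so $\pi_n(M/K_M)$ is stable. Since $M$ is stably parallelizable, this group contains a class of degree one. Composing with that class gives $\Sigma^3h=0$, contrary to (\ref{h}). Hence $\cat M\ge r$.

Next we show that $\cat(M\sharp N)\le k$. By Lemma~\ref{invariant}, (\ref{h}) and Proposition~\ref{cancel}, the complex
$$Y=(A\vee S^8\vee S^b)\cup_{\psi+\beta}e^n$$
has category at most $k$. Deform $f$ so that $f(M^\bullet)\subset A$. By the Hurewicz theorem, $f$ induces an isomorphism $\pi_n(M,M^\bullet)\to\pi_n(D,A)$. Thus $f_*\partial_M=\psi$ for a suitable orientation of $M$. The map $f\vee1$ then extends to a map $M\sharp N\to Y$, which is a $d$-equivalence by comparison of homology. Since
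$$2k+d-1=n+1,$$
Lemma~\ref{pull} with $c=2$ gives $\cat(M\sharp N)\le k$.

Finally, Theorem~\ref{main}(2) yields
$$r-1\le\cat M-1\le\cat(M\sharp N)\le r-1.$$
Hence $\cat M=r$ and $\cat(M\sharp N)=r-1$.
\end{proof}

If (\ref{formula}) fails with $\cat M\ge\cat N$, then $\cat M\ge3$. By Theorem~\ref{main}(3), a simply connected counterexample therefore has dimension at least $10$. This leaves the following question.

\begin{problem}
What is the least dimension of a simply connected counterexample to (\ref{formula})? It lies between $10$ and $25$.
\end{problem}

\begin{thebibliography}{CLOT}

\bibitem[BH]{BH} I. Berstein, P. Hilton, \emph{Category and generalized Hopf invariants}, Illinois J. Math. 4 (1960), 437--451.

\bibitem[BM]{BM} A. Blakers, W. Massey, \emph{Products in homotopy theory}, Ann. of Math. 58 (1953), 295--324.

\bibitem[Br]{Br} W. Browder, \emph{Surgery on Simply-Connected Manifolds}, Springer, 1972.

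\bibitem[CLOT]{CLOT} O. Cornea, G. Lupton, J. Oprea, D. Tanr\'e, \emph{Lusternik-Schnirelmann Category}, AMS, 2003.

\bibitem[Dr1]{Dr1} A. Dranishnikov, \emph{The LS-category of the product of lens spaces}, Algebr. Geom. Topol. 15 (2015); arXiv:1409.8316.

\bibitem[Dr2]{Dr2} A. Dranishnikov, \emph{On Iwase's manifolds}, arXiv:2011.04819.

\bibitem[DKR]{DKR} A. Dranishnikov, M. Katz, Yu. Rudyak, \emph{Small values of the Lusternik-Schnirelmann category for manifolds}, Geom. Topol. 12 (2008), 1711--1727.

\bibitem[DK]{DK} A. Dranishnikov, D. Kundu, \emph{Rudyak's conjecture for lower dimensional 1-connected manifolds}, arXiv:2508.18534.

\bibitem[DS1]{DS1} A. Dranishnikov, R. Sadykov, \emph{On the LS-category and topological complexity of a connected sum}, Proc. Amer. Math. Soc. 147 (2019), 2235--2244; arXiv:1707.07088, whose numbering we follow.

\bibitem[DS2]{DS2} A. Dranishnikov, R. Sadykov, \emph{The Lusternik-Schnirelmann category of connected sum}, Fund. Math. 251 (2020); arXiv:1909.12976, whose numbering we follow.

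\bibitem[DSc]{DSc} A. Dranishnikov, J. Scott, \emph{Surgery approach to Rudyak's conjecture}, arXiv:2008.06002.

\bibitem[GM]{GM} M. Golasi\'nski, J. Mukai, \emph{Gottlieb groups of spheres}, Topology 47 (2008); arXiv:math/0408256.

\bibitem[Iw1]{Iw1} N. Iwase, \emph{Ganea's conjecture on Lusternik-Schnirelmann category}, Bull. London Math. Soc. 30 (1998), 623--634.

\bibitem[Iw2]{Iw2} N. Iwase, \emph{Lusternik-Schnirelmann category of a sphere-bundle over a sphere}, Topology 42 (2003), 701--713; arXiv:math/0202120.

\bibitem[JW]{JW} I. M. James, J. H. C. Whitehead, \emph{The homotopy theory of sphere bundles over spheres (I)}, Proc. London Math. Soc. (3) 4 (1954), 196--218.

\bibitem[KW]{KW} J. Klein, B. Williams, \emph{Homotopical intersection theory, I}, Geom. Topol. 11 (2007), 939--977; arXiv:math/0512479.

\bibitem[NT]{NT} M. Nakaoka, H. Toda, \emph{On Jacobi identity for Whitehead products}, J. Inst. Polytech. Osaka City Univ. Ser. A 5 (1954), 1--13.

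\bibitem[Ne]{Ne} R. Newton, \emph{On Lusternik-Schnirelmann category of connected sums}, arXiv:1205.0216.

\bibitem[Ru]{Ru} Yu. Rudyak, \emph{On category weight and its applications}, Topology 38 (1999), 37--55.

\bibitem[SST]{SST} H. Scheerer, D. Stanley, D. Tanr\'e, \emph{Fibrewise construction applied to Lusternik-Schnirelmann category}, Israel J. Math. 131 (2002), 333--359.

\bibitem[To]{To} H. Toda, \emph{Composition Methods in Homotopy Groups of Spheres}, Ann. of Math. Studies 49, Princeton, 1962.

\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Surgery on Compact Manifolds}, 2nd ed., AMS, 1999.

\end{thebibliography}

\end{document}
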